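\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ex}[theo]{Example}
\newtheorem{step}{Step}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Supp}{Supp}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\e}{\varepsilon}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}

\begin{document}

\title[Ricci curvature on smoothings of klt pairs]{Ricci curvature on smoothings of klt pairs\\ with nef anti-canonical divisor}
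\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,\Delta)$ be a projective klt pair with $-(K_X+\Delta)$ nef, and let $M$ be a $\QQ$-Gorenstein smoothing of $X$. The boundary need not deform, and $-K_M$ need not even be pseudo-effective. We prove that the positivity of the pair survives on $M$ as Riemannian Ricci curvature. In particular, every such smoothing of a variety of Fano type has a metric of positive Ricci curvature, and every such smoothing of a variety of klt Calabi-Yau type has non-collapsed almost non-negative Ricci curvature. The proof rests on a Riemannian theorem that turns an $L^1$ lower bound for the Ricci curvature into a pointwise bound by a small conformal change.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Anti-canonical divisors and Ricci curvature}
All varieties are defined over the complex numbers. The study of nef anti-canonical divisors is modeled on the Riemannian geometry of non-negative Ricci curvature. For manifolds without a boundary divisor, the two are linked by the following results.

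\begin{itemize}
\item (Yau, \cite{Yau78}). Fano manifolds have metrics of positive Ricci curvature, and compact K\"ahler manifolds with $c_1=0$ have Ricci-flat metrics.
\item (Demailly-Peternell-Schneider, \cite{DPS93}). If $-K_X$ is nef, then every K\"ahler class contains metrics with $\Ric\geq-\e$ for every $\e>0$.
\end{itemize}

The structure theory has since moved to singular pairs. Extending \cite{CH19}, Matsumura-Wang \cite{MW} showed that a projective klt pair $(X,\Delta)$ with $-(K_X+\Delta)$ nef is built from rationally connected varieties and Calabi-Yau varieties. They had to avoid Riemannian geometry, and they point out in \cite[\S1.3]{MW} that it is unclear how to use it for pairs, even on a smooth $X$. Metric methods have recently been applied to fundamental groups in this setting \cite{FGSW26,Dai26}. We ask whether the two results above have counterparts for pairs, with \emph{smooth} metrics and \emph{pointwise} curvature bounds.

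K\"ahler metrics cannot provide them, since such bounds force the anti-canonical divisor itself to be nef. Conical K\"ahler-Einstein metrics along a smooth pluri-anti-canonical divisor of a Fano manifold can be smoothed with the same Ricci lower bound \cite{CDS15,Tia15}. For a general boundary, one only retains a bound $\Ric\geq-C$ (see \cite{Dat14,FGS20}). A singular $X$ raises a second difficulty. The smooth manifolds at hand are then the smoothings of $X$, and the boundary $\Delta$ may fail to extend to them.

\subsection{Smoothings of klt pairs with nef anti-log canonical divisor}
By a \emph{$\QQ$-Gorenstein smoothing} of a normal projective variety $X$, we mean a flat projective morphism $\cX\to T$ onto a smooth pointed curve $(T,0)$ such that $X_0=X$, the fibers $X_t$ with $t\neq0$ are smooth, and $K_{\cX}$ is $\QQ$-Cartier. We do not require any boundary divisor to extend to $\cX$, nor the singularities of $X$ to be isolated.

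\begin{theo}\label{thm-main}
Let $(X,\Delta)$ be a projective klt pair of dimension $n\geq2$ such that $-(K_X+\Delta)$ is nef, and let $\cX\to T$ be a $\QQ$-Gorenstein smoothing of $X$. Then there is a relatively ample line bundle $H$ with the following properties.
\begin{enumerate}
\item Let $\e>0$. For every $t\ne0$ sufficiently close to $0$, there are a K\"ahler metric $g$ on $X_t$ in the class $2\pi c_1(H)$ and a smooth function $u$ such that
\[
1\leq u\leq 1+\e,\qquad \Ric(u^{-2}g)\geq-\e .
\]
\item If $-(K_X+\Delta)$ is semi-ample, for instance if $K_X+\Delta\sim_\QQ0$, then these metrics can be chosen with diameter bounded independently of $\e$.
\item If $-(K_X+\Delta)$ is big, then for every $t\neq 0$ sufficiently close to $0$, the manifold $X_t$ has a conformally K\"ahler metric of positive Ricci curvature.
\end{enumerate}
\end{theo}

The smooth fibers are all diffeomorphic. Hence (2) says that their underlying manifold has almost non-negative Ricci curvature, with volume bounded from below. A flat deformation of a Gorenstein variety over a smooth curve is Gorenstein near that fiber, so (3) has the following consequence.

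\begin{cor}
A projective manifold that degenerates, in a flat projective family over a smooth curve, to a normal Gorenstein variety of Fano type admits a Riemannian metric of positive Ricci curvature. This applies in particular to degenerations to normal Gorenstein toric varieties.
\end{cor}

The trivial family over a smooth $X$ is allowed. For earlier results on toric manifolds, see \cite{BM07} for positive Ricci curvature in real dimension four and \cite{Wie12} for positive scalar curvature. In general, however, no positivity of the anti-canonical divisor is left on $X_t$, as a simple example already shows.

\begin{ex}
Let $Y$ be the blow-up of $\PP^n$ at finitely many distinct points. A general one-parameter group contracting onto a line degenerates $Y$ to the blow-up $X$ at distinct collinear points. Let $\Delta$ be $1-\eta$ times the strict transform of $n-1$ general hyperplanes through the line. For small $\eta>0$, the pair $(X,\Delta)$ is klt and $-(K_X+\Delta)$ is ample. Thus (3) applies to $X_t\simeq Y$, although $-K_Y$ is not pseudo-effective if the points are numerous and general.
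\end{ex}

Conclusion (3) fails for lc pairs, as shown by a ruled surface over an elliptic curve with a negative section as boundary.

Theorem \ref{thm-main} is deduced from a Riemannian result. Let $\theta(x,\rho)$ be the volume of the ball $B(x,\rho)$ divided by that of the Euclidean ball of the same radius and dimension, and let $\Ric_{\min}$ be the smallest eigenvalue of the Ricci tensor.

\begin{defi}\label{def-class}
For $m\geq3$ and $\Lambda\geq1$, let $\cM(m,\Lambda)$ be the class of closed connected Riemannian $m$-manifolds satisfying the following conditions.
\begin{itemize}
\item[(R1)] $\Ric\geq-\Lambda$.
\item[(R2)] $\theta(x,\rho)\geq\Lambda^{-1}$ for all $x$ and all $\rho\leq1$.
\item[(R3)] If $\rho\leq\Lambda^{-1}$ and $\theta(x,\rho)\geq1-\Lambda^{-1}$, then $|\Ric|(x)\leq\Lambda\rho^{-2}$.
\end{itemize}
\end{defi}

Condition (R3) holds if $|\Ric|\leq\Lambda$, but it also allows singularities of real codimension two to form.

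\begin{theo}\label{thm-conf}
Fix $m\geq 3$ and $\Lambda\geq 1$.
\begin{enumerate}
\item For $\kappa\in\RR$ and $\e>0$, there is $\delta>0$ with the following property. If $(M,g)\in\cM(m,\Lambda)$ satisfies
\[
\int_M(\kappa-\Ric_{\min})_+\,d\vol\leq\delta,
\]
then $\Ric(u^{-2}g)\geq\kappa-\e$ for a smooth function $u$ with $1\leq u\leq1+\e$.
\item For $a,D>0$, there is $\delta>0$ with the following property. If $(M,g)\in\cM(m,\Lambda)$ satisfies $\diam M\leq D$ and $\int_M(-\Ric_{\min})_+\,d\vol\leq\delta$, and if $\Ric\geq a$ on some ball of radius $a$, then a metric conformal to $g$ has positive Ricci curvature.
\end{enumerate}
\end{theo}

Conformal changes were used by Aubin \cite{Aub70} and Ehrlich \cite{Ehr76} to spread positive Ricci curvature over a fixed manifold. Carron-Mondello-Tewodrose \cite{CMT23} used them to turn Kato bounds into \emph{weighted} Ricci bounds. The weight cancels the Hessian of the conformal factor. Without a weight, one needs uniform estimates for elliptic operators in non-divergence form, and the estimates of \cite{Cab97,Kim04} assume bounds on sectional curvatures, which we do not have. Our substitute is Theorem \ref{thm-key}.

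\subsection{Open problems}
Theorem \ref{thm-main} falls short of two statements that one would like to have. First, we do not prove that $\e\cdot\diam^2$ can be made to tend to $0$ when $-(K_X+\Delta)$ is merely nef. Second, we do not prove that a smooth rationally connected $X$ has positive Ricci curvature when $-(K_X+\Delta)$ is nef but not big. Our method needs one point at which the Ricci curvature is already positive in every direction.

\subsection*{Organization of the paper}
Section \ref{sec-pre} collects the known results that we use. Section \ref{sec-conf} proves Theorem \ref{thm-conf} and involves no complex geometry. In Section \ref{sec-klt}, we construct K\"ahler metrics on $X_t$ to which Theorem \ref{thm-conf} applies.

\section{Preliminary results}\label{sec-pre}

\subsection{Notation and conventions}
Boundary divisors are effective $\QQ$-divisors. The Laplacian $\triangle=\tr\nabla^2$ is non-positive at a maximum. The letters $c,C$ denote positive constants that may change from line to line.

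The \emph{harmonic radius} $r(x)$ is the supremum of those $\rho$ for which $B(x,\rho)$ carries a harmonic chart with
\[
\tfrac12\delta_{jk}\leq g_{jk}\leq2\delta_{jk},\qquad
\rho\,\|\partial g\|_{C^0}+\rho^{3/2}[\partial g]_{C^{1/2}}\leq1 .
\]
It is positive, $1$-Lipschitz, and scales like a length. The class $\cM(m,\Lambda)$ is preserved by the rescalings $g\mapsto\rho^{-2}g$ with $\rho\leq1$.

\subsection{Limit spaces}
Every pointed sequence $M_i\in\cM(m,\Lambda)$ has a subsequence with a pointed Gromov-Hausdorff limit $Z$. We realize this convergence inside a proper metric space $W$ containing $Z$ and all the $M_i$. Neighborhoods of subsets of $Z$ are taken in $W$.

\begin{theo}[Anderson, Cheeger-Colding]\label{thm-limit}
The following statements hold.
\begin{enumerate}
\item Volumes of balls converge to the Hausdorff measures of balls in $Z$. The Bishop-Gromov inequality holds on $Z$, and $\Theta(z):=\lim_{\rho\to0}\theta(z,\rho)\leq1$ exists.
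\item The set $\cR:=\{\Theta=1\}$ is open, dense, and connected. For $M_i\ni z_i\to z$, the radii $r(z_i)$ are bounded away from $0$ if $z\in\cR$, and tend to $0$ otherwise.
\item The set $\cR$ is a Riemannian manifold of class $C^{1,\alpha}$. After passing to a subsequence, there are $C^2$ open embeddings $\Phi_i$ of an exhaustion of $\cR$ into $M_i$, converging to the inclusion $\cR\subset W$, such that $\Phi_i^*g_i\to g$ in $C^1_{\rm loc}$.
\item Assume that $\Ric(M_i)\geq-o(1)$ and that $\theta(z,\cdot)$ is a constant smaller than $1$. Then $Z$ is a metric cone with vertex $z$. It splits as $\RR^k\times C(Y)$ with $k\leq m-2$, where $\RR^k\times\{o\}$ is the set of all its vertices.
\end{enumerate}
\end{theo}

\begin{proof}
Statement (1) is proved in \cite{Col97,CC97}. If $\Theta(z)=1$, all small balls near $z_i$ have almost Euclidean volume. By (R3), the Ricci curvature is then bounded near $z_i$, and \cite{And90} bounds $r(z_i)$ from below. Conversely, such a lower bound gives $C^1$ convergence near $z$. This yields (3), the openness of $\cR$, and the assertion on $r(z_i)$. The closed set $Z\setminus\cR$ has Hausdorff dimension at most $m-2$ by \cite{CC97}, and so does not disconnect $Z$ by \cite[\S3]{CC00}. Statement (4) combines the volume cone theorem of \cite{CC96}, the cone-splitting principle (see \cite{CN13}), and the same dimension bound.
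\end{proof}

In case (4), let $y\colon Z\to\RR^k$ be the projection and let $\ell$ be the distance to the set of vertices. The squared distance to any vertex has Laplacian $2m$ on $\cR$ in the weak sense, and hence is $C^2$ in harmonic coordinates. Its gradient generates dilations, so its Hessian is $2g$. Applying this to several vertices, we obtain
\begin{equation}\label{eq-hess}
\nabla^2y_j=0,\qquad \tfrac12\nabla^2\ell^2=g-\sum_jdy_j^2\qquad\text{on }\cR,
\end{equation}
where $dy_1,\dots,dy_k,d\ell$ are orthonormal.

By compactness and the density of $\cR$, there is $\gamma=\gamma(m,\Lambda)\in(0,1/2)$ such that every ball $B(x,\rho/2)$ with $\rho\leq1$ contains a point at which $r\geq2\gamma\rho$. Consequently, the set
\[
G(x,\rho):=\{z\in B(x,\rho)\mid r(z)>\gamma\rho\}
\]
contains a ball of radius $\gamma\rho$.

\subsection{Monge-Amp\`ere equations in families}
We use the uniform versions of the estimates of Skoda and Ko{\l}odziej.

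\begin{theo}[{\cite[Theorem A and \S\S2--3]{DGG23}}]\label{thm-dgg}
Let $\cX\subset\PP^d\times T$ be a flat family of $n$-dimensional varieties with $X_0$ normal and $X_t$ smooth for $t\neq0$. Let $\omega_0$ be the Fubini-Study form. The following estimates hold uniformly for $t\neq0$ near $0$.
\begin{enumerate}
\item There are $c,C>0$ such that $\int_{X_t}e^{-c(\varphi-\sup\varphi)}\omega_0^n\leq C$ for all $\omega_0$-psh functions $\varphi$ on $X_t$.
\item If $\omega_0+\ddb\varphi$ is a K\"ahler form on $X_t$ with volume form $f\omega_0^n$, then $\osc\varphi$ is bounded in terms of $q$ and $\|f\|_{L^q(\omega_0^n)}$, for any $q>1$.
\end{enumerate}
\end{theo}

\section{From integral to pointwise Ricci bounds}\label{sec-conf}

\subsection{Setting and goal for this section}
Let $M\in\cM(m,\Lambda)$, and let $SM$ be its unit tangent bundle. For $w\in C^2(M)$, we define a function on $SM$ by
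\[
Lw(x,v):=\triangle w(x)+(m-2)\nabla^2w(v,v).
\]
The conformal change formula reads
\[
\Ric(u^{-2}g)(v,v)=\Ric(g)(v,v)+u^{-1}Lu-(m-1)u^{-2}|\nabla u|^2 .
\]
Take $u=(1-(m-2)w)^{-1/(m-2)}$ with $0\leq w<1/(m-2)$. The first two derivatives of $u$ with respect to $w$ are $u^{m-1}$ and $(m-1)u^{2m-3}$. The gradient term is therefore absorbed, and we get
\begin{equation}\label{eq-conf}
\Ric(u^{-2}g)(v,v)\geq\Ric(g)(v,v)+u^{m-2}Lw\qquad\text{on }SM .
\end{equation}
We will find $w$ by duality.

\begin{defi}
A non-zero finite positive measure $\mu$ on $SM$ is \emph{admissible} if $\int(L\phi-\phi)\,d\mu\leq0$ for every smooth function $\phi\geq0$ on $M$. We also write $\mu$ for its push-forward to $M$.
\end{defi}

By approximation, the inequality holds for non-negative $C^2$ functions. Admissibility is preserved by the rescalings $g\mapsto\rho^{-2}g$ with $\rho\leq1$, since they multiply $L$ by $\rho^2$. These measures play the role of the adjoint solutions studied in \cite{Bau84,FS84}.

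\begin{lemm}\label{lem-dual}
Let $V$ be a continuous function on $M$ such that $\int V\,d\mu<0$ for every admissible $\mu$. Then there is a smooth function $w$ with $0\leq w\leq\max(-V)$ and $Lw>V$.
\end{lemm}

\begin{proof}
Suppose that the convex set $\{Lw-w-V\mid 0\leq w\in C^\infty(M)\}$ contains no positive function on $SM$. By the Hahn-Banach theorem, there is a probability measure $\mu$ with $\int(Lw-w-V)\,d\mu\leq0$ for all such $w$. Scaling $w$ shows that $\mu$ is admissible, while $w=0$ gives $\int V\,d\mu\geq0$. This is a contradiction. Hence $Lw-w>V$ for some $w\geq0$. At a maximum of $w$, we have $Lw\leq0$ and thus $w<-V$.
\end{proof}

It remains to show that admissible measures do not concentrate on sets of small volume. The main point is to control them where the harmonic radius is small.

\begin{theo}\label{thm-key}
Set $p:=1+\frac1{2m}$. There is $C=C(m,\Lambda)$ such that
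\[
\int_Mr^{-p}\,d\mu\leq C\mu(M)
\]
for every $M\in\cM(m,\Lambda)$ and every admissible measure $\mu$.
\end{theo}

The inequality $p>1$ is what makes the proof work. Transplanting a test function from a limit space creates an error of size $r^{-1}$, and the estimate, applied inductively, makes this error negligible.

\subsection{Test functions on limit spaces}
In this subsection, $M_i\to Z$ is as in Theorem \ref{thm-limit}, and $\mu_i$ is an admissible measure on $M_i$.

\begin{lemm}\label{lem-harnack}
Let $K\subset\cR$ be compact, and let $U_*$ be a neighborhood of a point of $\cR$. Then there are a neighborhood $U$ of $K$ and a constant $C$ such that $\mu_i(U)\leq C\mu_i(U_*)$ for large $i$.
\end{lemm}

\begin{proof}
Take concentric coordinate balls $B_s\subset B_{2s}\subset B_{3s}$, relatively compact in a chart of $\cR$, and transport them to $M_i$ by $\Phi_i$. In these coordinates, $L$ has uniformly bounded coefficients and is uniformly elliptic. For $h:=(9s^2-|x|^2)_+$ and $N\geq3$, we have
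\[
Lh^N-h^N\geq h^{N-2}\big(cN(N-1)|x|^2-CN\big).
\]
If $N$ is large, the right-hand side is non-negative outside $B_s$ and has a positive lower bound on $B_{2s}\setminus B_s$. Admissibility gives $\mu_i(B_{2s})\leq C\mu_i(B_s)$. Since $\cR$ is connected, the lemma follows by using finitely many chains of such balls.
\end{proof}

We will apply this lemma to the sets $\{r\geq c\}\subset M_i$, intersected with a fixed bounded subset of $W$. Their limit points form a compact subset of $\cR$ by Theorem \ref{thm-limit} (2).

\begin{lemm}\label{lem-transplant}
Let $\phi\geq0$ be a compactly supported Lipschitz function on $Z$ that is $C^2$ on $\cR$ with bounded Hessian. Let $U$ be a bounded neighborhood of $\Supp\phi$. There is a constant $C$ such that, for every small $\delta>0$ and all $i$ large depending on $\delta$, there is a $C^2$ function $\phi_i$ on $M_i$, supported in $U$, with
\[
0\leq\phi_i\leq C,\qquad|\nabla^2\phi_i|\leq C(1+r^{-1}),\qquad
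\phi_i=\phi\circ\Phi_i^{-1}\ \text{ on }U\cap\{r\geq\delta\}.
\]
\end{lemm}

\begin{proof}
Extend $\phi$ to a Lipschitz function $\hat\phi\geq0$ on $W$ with compact support in the interior of $U$. The function $s:=\min(r,\delta)$ is $1$-Lipschitz. A Whitney covering and cut-off functions in harmonic charts give a partition of unity $\{\chi_j\}$ on $M_i$, subordinate to balls $B(x_j,s(x_j)/10)$ of bounded overlap, with $|\nabla\chi_j|\leq Cs^{-1}$ and $|\nabla^2\chi_j|\leq Cs^{-2}$.

If $r(x_j)<\delta/2$, let $f_j$ be the constant $\hat\phi(x_j)$. Otherwise, let $f_j:=\phi\circ\Phi_i^{-1}$, understood to be $0$ outside $U$. Set $\phi_i:=\sum\chi_jf_j$. Only the Hessian bound at a point $x$ with $r(x)<\delta$ needs proof. On $\{r\geq\delta/4\}$, the difference $\phi\circ\Phi_i^{-1}-\hat\phi$ tends to $0$ uniformly. Thus, for large $i$ and every $j$ with $x\in\Supp\chi_j$, we have
\[
|f_j(x)-\hat\phi(x)|\leq Cr(x),\qquad|\nabla f_j|(x)+|\nabla^2f_j|(x)\leq C,
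\]
where $C$ is independent of $\delta$. Since $\sum\nabla^2\chi_j=0$, this gives $|\nabla^2\phi_i|(x)\leq C/r(x)$.
\end{proof}

\subsection{Admissible measures near the singular set}
We prove Theorem \ref{thm-key} by a descending induction on the volume ratio. The use of volume pinching and cone splitting is inspired by \cite{CN13}.

\begin{proof}[Proof of Theorem \ref{thm-key}]
For $\rho\leq1$, consider the scale-invariant quantity
\[
Q(x,\rho):=\frac1{\mu(G(x,\rho))}\int_{B(x,\rho)}\big(1+(\rho/r)^p\big)\,d\mu .
\]
The denominator is positive by Lemma \ref{lem-harnack}, applied to a constant sequence. For fixed $(M,\mu)$, the function $Q$ is bounded. Indeed, any pointed sequence of rescalings of $M$ subconverges to a rescaling of $M$ or to $\RR^m$. Such a limit has no singular point, so Lemma \ref{lem-harnack} applies to the whole unit ball.

We say that $(x,\rho)$ is \emph{$(\vartheta,A)$-controlled} if $A\rho\leq1$ and $\theta(z,s)\geq\vartheta$ whenever $d(x,z)+s\leq A\rho$. Consider the following statement.
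\begin{itemize}
\item[$P(\vartheta)$:] There are $A\geq2$ and $\Gamma$ such that $Q(x,\rho)\leq\Gamma$ for all $M\in\cM(m,\Lambda)$, all admissible $\mu$, and all $(\vartheta,A)$-controlled $(x,\rho)$.
\end{itemize}
It is vacuous for $\vartheta>1$, and it implies $P(\vartheta')$ for $\vartheta'>\vartheta$. By (R2), the theorem follows from $P(\Lambda^{-1})$ upon covering $M$ by balls of radius $A^{-1}$ with bounded overlap. We therefore assume that
\[
\vartheta_0:=\inf\{\vartheta>0\mid P(\vartheta)\text{ holds}\}>0
\]
and derive a contradiction.

Set $\vartheta_i:=(1-1/i)\vartheta_0$. Since $P(\vartheta_i)$ fails, there are $(M_i,\mu_i)$ for which the supremum $\Gamma_i$ of $Q$ over the $(\vartheta_i,i)$-controlled pairs is at least $i$. As noted above, $\Gamma_i$ is finite. Choose such a pair with $Q(x_i,\rho_i)\geq\Gamma_i/2$. Rescale the metric so that $\rho_i=1$, and normalize $\mu_i(G(x_i,1))=1$. Then
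\begin{equation}\label{eq-large}
\int_{B(x_i,1)}(1+r^{-p})\,d\mu_i\geq\Gamma_i/2\longrightarrow\infty .
\end{equation}
Pass to a limit $(M_i,x_i)\to(Z,x)$. We have $\Ric(M_i)\geq-\Lambda/i^2$, and every ball in $Z$ satisfies $\theta\geq\vartheta_0$. Since $G(x_i,1)$ contains a ball of radius $\gamma$, we may assume that $\mu_i(U_*)\leq1$ for a fixed neighborhood $U_*$ of a point of $\cR$. Set
\[
\Sigma:=\{z\in Z\setminus\cR\mid\Theta(z)=\vartheta_0\}.
\]

\setcounter{step}{0}
\begin{step}[\bf Estimate away from $\Sigma$]
We claim that every compact set $K\subset Z\setminus\Sigma$ has a neighborhood $U$ with
\begin{equation}\label{eq-away}
\limsup_{i\to\infty}\int_U(1+r^{-p})\,d\mu_i<\infty .
\end{equation}
It suffices to treat one point $z$. For $z\in\cR$, this is Lemma \ref{lem-harnack}. Otherwise we can choose $\vartheta_0<\vartheta<\vartheta'<\Theta(z)$. Let $A,\Gamma$ be given by $P(\vartheta)$, take $s\leq 1$ with $\theta(z,s)>\vartheta'$, and let $M_i\ni z_i\to z$. By volume convergence, there is $\rho\leq s/A$ such that $\theta(\cdot,s)>\vartheta'$ on $B(z_i,A\rho)$ for large $i$. By the Bishop-Gromov inequality, $(z_i,\rho)$ is then $(\vartheta,A)$-controlled for large $i$. Hence $Q(z_i,\rho)\leq\Gamma$. Since $\mu_i(G(z_i,\rho))$ is bounded by Lemma \ref{lem-harnack}, the claim follows.

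By \eqref{eq-large}, the set $\Sigma$ is not empty. For $z\in\Sigma$, the function $\theta(z,\cdot)$ is non-increasing, starts at $\vartheta_0$, and is at least $\vartheta_0$. Thus it is constant, and Theorem \ref{thm-limit} (4) applies. The density at any vertex equals the asymptotic volume ratio $\vartheta_0$. Therefore
\[
Z=\RR^k\times C(Y),\qquad\Sigma=\{\ell=0\},\qquad k\leq m-2 .
\]
We normalize $y(x)=0$, and extend $|y|$ and $\ell$ to $1$-Lipschitz functions on $W$.
\end{step}

\begin{step}[\bf Decay of the measure toward $\Sigma$]
For small $\tau>0$, set
\[
N_i(\tau):=\{z\in B(x_i,2)\mid|y|\leq3/2,\ \ell\leq3\tau,\ r\geq\gamma\tau\}.
\]
We show that
\begin{equation}\label{eq-decay}
\limsup_{i\to\infty}\mu_i(N_i(\tau))\leq C\tau^{1+1/m}
\end{equation}
with $C$ independent of $\tau$.

Set $\beta:=1-1/m$. By \eqref{eq-hess}, the eigenvalues of $\nabla^2\ell^\beta$ are $\beta\ell^{\beta-2}$ times the following numbers: $\beta-1$ once, $0$ with multiplicity $k$, and $1$ with multiplicity $m-k-1\geq1$. Hence, over $\cR$,
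\[
L\ell^\beta\geq\beta\ell^{\beta-2}\big(\beta-(m-2)(1-\beta)\big)=\frac\beta m\,\ell^{-1-1/m}.
\]
Set $f:=\ell^\beta-(|y|-2)_+^3$. We can fix $\ell_0\in(0,1/4)$ such that
\[
Lf-f\geq c\,\ell^{-1-1/m}\qquad\text{over }\cR\cap\{\ell\leq2\ell_0,\ |y|\leq3\}.
\]
Let $\tau<\ell_0/4$. Take a smooth convex function $\chi$ with $0\leq\chi'\leq1$, such that $\chi(s)=0$ for $s\leq(\gamma\tau/4)^\beta$ and $\chi'(s)=1$ for $s\geq(\gamma\tau/2)^\beta$. Note that $\chi(s)\leq s\chi'(s)$. Take a cut-off function $\zeta$, independent of $\tau$, equal to $1$ on $[0,\ell_0]$ and to $0$ on $[2\ell_0,\infty)$. The function
\[
\phi:=\zeta(\ell)\chi(f)
\]
is supported in the compact set $\{\gamma\tau/4\leq\ell\leq2\ell_0,\ |y|\leq3\}$, which is disjoint from $\Sigma$. It satisfies the assumptions of Lemma \ref{lem-transplant}. The term of $L\phi$ containing $\chi''$ is non-negative. Thus, over $\cR$, we have:
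\begin{itemize}
\item $L\phi-\phi\geq0$ outside $K_0:=\{\ell_0\leq\ell\leq2\ell_0,\ |y|\leq3\}$;
\item $L\phi-\phi\geq-C$ on $K_0$;
\item $L\phi-\phi\geq c\tau^{-1-1/m}$ on $\{\gamma\tau/2\leq\ell\leq4\tau,\ |y|\leq2\}$.
\end{itemize}
Here $c$ and $C$ are independent of $\tau$.

Take bounded neighborhoods $U_0$ of $K_0$ and $U$ of $\Supp\phi$ satisfying \eqref{eq-away}, with $U_0$ independent of $\tau$. Let $\phi_i$ be given by Lemma \ref{lem-transplant} for some small $\delta<\gamma\tau$. The harmonic radius is $1$-Lipschitz and tends to $0$ at $\Sigma$. Hence all limit points of $N_i(\tau)$ satisfy $\ell\geq\gamma\tau$, and they lie in the interior of the set in the third item. On $\{r\geq\delta\}$, the three inequalities pass to $\phi_i$ with an error that tends to $0$ uniformly. On $\{r<\delta\}$, we have
\[
|L\phi_i-\phi_i|\leq C_\tau r^{-1}\leq C_\tau\delta^{p-1}r^{-p}.
\]
The admissibility of $\mu_i$ now gives
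\[
c\tau^{-1-1/m}\mu_i(N_i(\tau))\leq C\mu_i(U_0)+o(1)\mu_i(U)+C_\tau\delta^{p-1}\int_Ur^{-p}\,d\mu_i .
\]
We let $i\to\infty$ and then $\delta\to0$. By \eqref{eq-away}, this proves \eqref{eq-decay}.
\end{step}

\begin{step}[\bf Conclusion]
Let $\{z_j\}$ be a maximal $\tau$-separated subset of $B(x_i,1)\cap\{\ell<\tau\}$. The balls $B(z_j,\tau)$ cover this set, and their overlap is bounded independently of $\tau$ and $i$. For large $i$, we have $G(z_j,\tau)\subset N_i(\tau)$. Moreover, $1+i\tau\leq i$, so each $(z_j,\tau)$ comes from a $(\vartheta_i,i)$-controlled pair for the original metric. Thus $Q(z_j,\tau)\leq\Gamma_i$, and \eqref{eq-decay} yields
\[
\int_{B(x_i,1)\cap\{\ell<\tau\}}(1+r^{-p})\,d\mu_i
\leq\tau^{-p}\,\Gamma_i\sum_j\mu_i(G(z_j,\tau))\leq C\tau^{1/(2m)}\Gamma_i
\]
for large $i$. Fix $\tau$ with $C\tau^{1/(2m)}\leq1/4$. The integral over $B(x_i,1)\cap\{\ell\geq\tau\}$ is bounded by Step 1. Hence \eqref{eq-large} gives $\Gamma_i/2\leq\Gamma_i/4+O(1)$, which is a contradiction.\qedhere
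\end{step}
\end{proof}

\subsection{Construction of the conformal factor}

\begin{prop}\label{prop-measure}
Let $M\in\cM(m,\Lambda)$, and let $\mu$ be an admissible probability measure.
\begin{enumerate}
\item For $\eta>0$, there is $\delta=\delta(m,\Lambda,\eta)>0$ such that $\int V\,d\mu<\eta$ for every continuous function $V\colon M\to[0,1]$ with $\int V\,d\vol\leq\delta$.
\item If $\diam M\leq D$, then $\mu(B(x,a))\geq c(m,\Lambda,D,a)>0$ for all $x\in M$ and $a>0$.
\end{enumerate}
\end{prop}

\begin{proof}
By Theorem \ref{thm-key}, we have $\mu(\{r<s\})\leq Cs^p$. Fix $s\leq 1$ such that this is smaller than $\eta/2$ and $1/2$.

(1) On $\{r\geq s\}$, we use the classical argument of Alexandrov and Krylov (cf.\ \cite{FS84}). Cover this set by balls $B(x_j,s/100)$ with $r(x_j)\geq s$ such that the balls $B(x_j,s)$ have bounded overlap. Work in a harmonic chart centered at $x_j$. For a smooth function $f>V$ on the closed coordinate ball $\bar B_{s/2}$, there is a smooth convex function $w$ with $\det D^2w=f^m$ and zero boundary values \cite{CNS84}. Alexandrov's estimate and convexity give
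\[
\sup_{B_{s/2}}|w|+\sup_{B_{s/4}}|Dw|\leq C_s\|f\|_{L^m}.
\]
Let $\zeta$ be a cut-off function supported in $B_{s/4}$ and equal to $1$ on $B_{s/8}$. By the arithmetic-geometric mean inequality, the function $\phi:=\zeta\cdot(w-\min w)\geq 0$ satisfies
\[
L\phi-\phi\geq c\zeta f-C_s\|f\|_{L^m}.
\]
We integrate this over the support of $\zeta$, let $f$ decrease to $V$, and sum over $j$. The result is
\[
\int_{\{r\geq s\}}V\,d\mu\leq C_s\|V\|_{L^m(M)}\sum_j\mu(B(x_j,s))\leq C_s\delta^{1/m}.
\]
This proves (1).

(2) Suppose that $\mu_i(B(x_i,a))\to0$ along a sequence, which we may assume to have a compact limit. Since $\cR$ is dense, Lemma \ref{lem-harnack} gives $1/2\leq\mu_i(\{r\geq s\})\leq C\mu_i(B(x_i,a))$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-conf}]
(1) The function $V:=(\kappa-\Ric_{\min})_+$ is at most $|\kappa|+\Lambda$. Let $\eta>0$ be small. If $\delta$ is small, Proposition \ref{prop-measure} (1) allows us to apply Lemma \ref{lem-dual} to $V-\eta$. We obtain $w$ with $0\leq w\leq\eta$ and $Lw>V-\eta$. The associated function $u$ satisfies $1\leq u^{m-2}\leq2$. By \eqref{eq-conf}, for every $g$-unit vector $v$,
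\[
\Ric(u^{-2}g)(v,v)\geq\kappa-V+u^{m-2}(V-\eta)\geq\kappa-2\eta .
\]
Since $u\to1$ uniformly as $\eta\to0$, the conclusion follows.

(2) Set $V:=(-\Ric_{\min})_+$, and let $B(x,a)$ be the given ball. Take a continuous function $\zeta\colon M\to[0,a]$ supported in this ball and equal to $a$ on $B(x,a/2)$. Then $\Ric\geq\zeta-V$. By Proposition \ref{prop-measure} (2), there is a uniform $b>0$ such that $\int\zeta\,d\mu\geq2b$ for all admissible probability measures $\mu$. Fix $\sigma\in(0,1/2]$ with $(m-2)\sigma a\leq1/2$. If $\delta$ is small, then $\int V\,d\mu<\sigma b$ for all these $\mu$. Lemma \ref{lem-dual} gives $w$ with $0\leq w\leq\sigma a$ and $Lw>V-\sigma\zeta+\sigma b$. Again $1\leq u^{m-2}\leq2$, and so
\[
\Ric(u^{-2}g)(v,v)\geq\zeta-V+u^{m-2}(V-\sigma\zeta+\sigma b)\geq\sigma b>0 .\qedhere
\]
\end{proof}

\section{K\"ahler metrics on smoothings of klt pairs}\label{sec-klt}

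\subsection{Ricci forms induced by holomorphic maps}
We first give a criterion for (R3). It is a variant of an argument of Sz\'ekelyhidi \cite[\S3]{Sze16}.

\begin{lemm}\label{lem-reg}
Fix a compact K\"ahler manifold $(P,\omega_P)$, an integer $n$, and a constant $C_0$. There is $\Lambda$ such that {\rm(R3)} holds for every compact K\"ahler $n$-fold $(Y,\omega)$ admitting a holomorphic map $F\colon Y\to P$ with
\[
-C_0\omega\leq\Ric(\omega)-F^*\omega_P\leq C_0\omega .
\]
\end{lemm}

\begin{proof}
Set $e:=\tr_\omega F^*\omega_P$. We have $\Ric\geq-C_0$ and $|\Ric|\leq C(1+e)$. The Chern-Lu formula gives $\triangle e\geq-Ce-Ce^2$.

If the lemma fails, there is a sequence of such manifolds with $\rho_i\to0$, $\theta(x_i,\rho_i)\to1$, and $\rho_i^2e(x_i)\to\infty$. Choose $s_i$ with $s_i/\rho_i\to0$ and $s_i^2e(x_i)\to\infty$. Let $z_i$ maximize $e(z)(s_i-d(x_i,z))^2$ on $B(x_i,s_i)$, and multiply the metric by $e(z_i)$, which tends to $\infty$. In the new metrics, $e(z_i)=1$, and $e\leq4$ on balls about $z_i$ whose radii tend to $\infty$. On these balls, the Ricci curvature is bounded and $\triangle e\geq-Ce$.

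Since $s_i/\rho_i\to0$, the Bishop-Gromov inequality shows that $\theta(z_i,\rho)\to1$ in the new metrics for each fixed $\rho$. By \cite{Col97,And90}, a subsequence converges to flat $\RR^{2n}$ in $C^1_{\rm loc}$, in harmonic coordinates. The scalar curvature is linear in the second derivatives of the metric, so an integration by parts shows that it tends to $0$ as a distribution. As $\tr_\omega\Ric(\omega)-e\to0$ uniformly and $e\geq0$, we obtain $\int_{B(z_i,1)}e\to0$. The mean value inequality for $\triangle e\geq-Ce$ now contradicts $e(z_i)=1$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm-main}]
We regard $t$ as a local coordinate on $T$, and shrink $T$ when necessary. All constants below are independent of $t\neq0$.

\setcounter{step}{0}
\begin{step}[\bf The Monge-Amp\`ere equation]
Since $K_X$ is $\QQ$-Cartier, so is $\Delta$. Choose $N$ such that $NK_{\cX/T}$ and $N\Delta$ are Cartier. Write $-NK_{\cX/T}$ as a difference of relatively very ample divisors. This gives an embedding
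\[
\cX\subset P_0\times T,\qquad P_0:=\PP^{d_1}\times\PP^{d_2},\qquad\cO_{\cX}(-NK_{\cX/T})\simeq\cO(1,-1).
\]
Let $\omega_1,\omega_2$ be the Fubini-Study curvature forms of the two factors. Set $H:=\cO(1,1)$ and $\omega_0:=\omega_1+\omega_2$. For a local generator $\sigma$ of $NK_{\cX/T}$, the expression $\nu_t:=|\sigma\wedge\bar\sigma|^{1/N}/\|\sigma\|^{2/N}$ defines a volume form on the smooth locus of $X_t$. Its Ricci form is $(\omega_1-\omega_2)/N$.

Although $\Delta$ need not extend to a divisor on $\cX$, it extends as an ideal. Choose sections $s=(s_1,\dots,s_l)$ of some $kH$ on $P_0$ that generate the ideal sheaf of the subscheme $N\Delta\subset X\subset P_0$. Set
\[
\psi_t:=\frac1N\log(\|s\|^2+|t|^2),\qquad X^\circ:=X_{\rm reg}\setminus\Supp\Delta .
\]
On $X^\circ$, the form $(\omega_1-\omega_2)/N+\ddb\psi_0$ is the curvature of a Hermitian metric on $-(K_X+\Delta)$ that is smooth on all of $X$.

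Choose a rational number $\lambda\in[0,1]$ such that $-(K_X+\Delta)+\lambda H$ is semi-ample. For (1), we take $0<\lambda\leq\e/2$. For (2) and (3), we take $\lambda=0$, using the basepoint-free theorem \cite[Theorem 3.3]{KM98} in case (3). Smooth functions on $X$ extend to $P_0$. Hence there is $h\in C^\infty(P_0)$ such that the forms
\[
\eta_t:=\frac{\omega_1-\omega_2}N+\ddb(\psi_t+h)+\lambda\omega_0
\]
satisfy $\eta_0|_{X^\circ}\geq0$. In case (3), we can also arrange that $\eta_0|_{X^\circ}$ is positive at some point.

Let $f_t$ be the function on $X_t$ with $f_t\omega_0^n=c_te^{-\psi_t-h}\nu_t$, where the constant $c_t$ is chosen so that $f_t$ has mean value $1$. By \cite{Yau78}, there is a K\"ahler form $\omega=\omega_0+\ddb\varphi$ on $X_t$ with $\omega^n=e^{\lambda\varphi}f_t\omega_0^n$. It satisfies
\begin{equation}\label{eq-ric}
\Ric(\omega)=-\lambda\omega+\eta_t|_{X_t}.
\end{equation}
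\end{step}

\begin{step}[\bf Uniform bounds for the potentials]
We claim that $\|f_t\|_{L^q(\omega_0^n)}\leq C$ for some $q>1$. Let $\mathfrak a\subset\cO_{\cX}$ be generated by the $s_j$, so that $\mathfrak a\cO_X=\cO_X(-N\Delta)$. Let $\mathfrak b$ be the ideal defined by the image of $(\Omega^n_{\cX/T})^{\otimes N}\to\cO_{\cX}(NK_{\cX/T})$. Write $|\mathfrak a|$ and $|\mathfrak b|$ for the norms of systems of local generators. Then $\omega_0^n$ is uniformly comparable to $|\mathfrak b|^{2/N}\nu_t$ on the fibers. The constants $c_t$ are bounded from above, as one sees by integrating near a point of $X^\circ$. It thus suffices to bound the mass of
\begin{equation}\label{eq-mass}
|\mathfrak a|^{-2q/N}\,|\mathfrak b|^{-2(q-1)/N}\,\nu_t .
\end{equation}

For rational $q>1$ close to $1$, the pair $(X,\mathfrak a^{q/N}\mathfrak b^{(q-1)/N})$ is klt. By inversion of adjunction \cite[Theorem 5.50]{KM98}, applied to general members of the ideals, the pair $(\cX,X,\mathfrak a^{q/N}\mathfrak b^{(q-1)/N})$ is plt near $X$. Cover the central fiber of a log resolution by finitely many polydiscs with coordinates $z_0,\dots,z_n$ in which $t=\prod z_j^{b_j}$. The product of \eqref{eq-mass} with $|dt/t|^2$ is comparable to $\prod|z_j|^{2a_j}|dz_j/z_j|^2$. Here the log discrepancy $a_j$ is positive, except on the strict transform of $X$, where it is $0$. In each polydisc, we can therefore number the coordinates so that $b_0>0$, $a_0\geq0$, and $a_j>0$ for $j\geq1$. Eliminating $z_0$, we bound the mass of \eqref{eq-mass} in this polydisc by
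\[
C\int\prod_{j\geq1}|z_j|^{2a_j-2}|dz_j|^2<\infty .
\]
This proves the claim.

If $\lambda>0$, Jensen's inequality gives $\int\varphi f_t\omega_0^n\leq0$. Then $\sup\varphi\leq C$ by H\"older's inequality and Theorem \ref{thm-dgg} (1). In all cases, Theorem \ref{thm-dgg} (2) now gives
\begin{equation}\label{eq-c0}
\|\omega^n/\omega_0^n\|_{L^q(\omega_0^n)}\leq C,\qquad\osc\varphi\leq C .
\end{equation}
\end{step}

\begin{step}[\bf Conditions (R1) and (R3)]
Let $P\to P_0$ be the projective completion of the vector bundle $(kH)^{\oplus l}$. The form $N^{-1}\ddb\log(1+\|\xi\|^2)$ on this vector bundle extends smoothly to $P$, and is positive on the fibers. Adding $A\omega_0$ for a large $A$, we obtain a K\"ahler form $\omega_P$. The section $F:=s/|t|$ is a holomorphic map $X_t\to P$, and
\[
F^*\omega_P=\ddb\psi_t+A\omega_0 .
\]
In particular, \eqref{eq-ric} gives $\Ric(\omega)\geq-\omega-C\omega_0$. The Chern-Lu inequality for the inclusion $X_t\subset P_0$ yields
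\[
\tr_\omega\ddb\log\tr_\omega\omega_0\geq-1-C_1\tr_\omega\omega_0 .
\]
Since $\tr_\omega\ddb\varphi=n-\tr_\omega\omega_0$, the maximum principle for $\log\tr_\omega\omega_0-(C_1+1)\varphi$ and \eqref{eq-c0} give
\begin{equation}\label{eq-schwarz}
\omega_0\leq C\omega .
\end{equation}
Therefore $-C\omega\leq\Ric(\omega)-F^*\omega_P\leq C\omega$. This proves (R1), and Lemma \ref{lem-reg} proves (R3).
\end{step}

\begin{step}[\bf Condition (R2) and the diameter]
We use an auxiliary equation, following the idea of \cite{FGS20}. Let $x\in X_t$ and $v:=\int_{B(x,2)}\omega^n$. For a large constant $J$, choose a smooth function $\chi\colon X_t\to[1,J]$ equal to $J$ on $B(x,1)$ and to $1$ outside $B(x,2)$. Solve
\[
(\omega_0+\ddb\varphi')^n=c'\chi\,\omega^n,
\]
where $c'\leq1$ is the normalizing constant. Set $q':=(1+q)/2$. By the Cauchy-Schwarz inequality and \eqref{eq-c0},
\[
\int_{X_t}(\chi\,\omega^n/\omega_0^n)^{q'}\omega_0^n\leq C+CJ^{q'}v^{1/2}.
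\]
Suppose that $v$ is small, depending on $J$. Then $c'\geq1/2$, and Theorem \ref{thm-dgg} gives $\osc(\varphi'-\varphi)\leq C_2$ with $C_2$ independent of $J$. Hence the maximum of
\[
\varphi'-\varphi-(C_2+1)\,d(x,\cdot)^2
\]
is attained in $B(x,1)$. On this ball, however, the arithmetic-geometric mean inequality gives
\[
\tr_\omega\ddb(\varphi'-\varphi)\geq n(J/2)^{1/n}-n,
\]
while (R1) gives $\triangle d(x,\cdot)^2\leq C$ in the barrier sense. This is a contradiction for a fixed large $J$. Thus $v\geq c>0$. The Bishop-Gromov inequality gives (R2). Since the total volume is fixed, we also obtain $\diam(X_t,\omega)\leq D$.
\end{step}

\begin{step}[\bf Conclusion]
We have shown that $(X_t,\omega)\in\cM(2n,\Lambda)$ with $\Lambda$ independent of $t$. Let $K\subset X^\circ$ be compact. Take a neighborhood $U$ of $K$ that is relatively compact in the open subset of $\cX$ where $\cX\to T$ is smooth and $s\neq0$. Since $\eta_0|_{X^\circ}\geq0$, we have $\eta_t|_{X_t}\geq-o(1)\omega_0$ on $X_t\cap U$ as $t\to0$. By \eqref{eq-ric} and \eqref{eq-schwarz},
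\[
\Ric(\omega)\geq-(\lambda+o(1))\,\omega\qquad\text{on }X_t\cap U .
\]
All fibers have the same degree, so
\[
\limsup_{t\to0}\int_{X_t\setminus U}\omega_0^n\leq\int_{X\setminus K}\omega_0^n .
\]
The right-hand side is arbitrarily small for large $K$. By \eqref{eq-c0} and H\"older's inequality, the same is true of the $\omega$-volume of $X_t\setminus U$. Together with (R1), this shows that
\[
\int_{X_t}(-\lambda-\Ric_{\min})_+\,\omega^n\longrightarrow0\qquad(t\to0).
\]
Theorem \ref{thm-conf} (1) with $\kappa=-\lambda$ proves (1). If $-(K_X+\Delta)$ is semi-ample, then $\lambda=0$ and the K\"ahler metrics do not depend on $\e$. The diameter bound of Step 4 proves (2).

In case (3), choose a point of $X^\circ$ at which $\eta_0|_{X^\circ}$ is positive. On the intersection of $X_t$ with a small fixed neighborhood of this point, we have $\Ric(\omega)\geq c\omega_0$ and $\omega^n\leq C\omega_0^n$ for small $t$. By \eqref{eq-schwarz}, the forms $\omega$ and $\omega_0$ are uniformly equivalent there. Hence $\Ric(\omega)\geq a\omega$ on an $\omega$-ball of radius $a$, with $a>0$ independent of $t$. Theorem \ref{thm-conf} (2) completes the proof.\qedhere
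\end{step}
\end{proof}

\end{document}
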